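\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{\bf Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Odd}{Odd}
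\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Using Elliptic Curves to Describe the Diophantine Subsets of Cyclotomic Towers, Including $\Q(\mu_{p^\infty})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an infinite abelian extension of $\Q$ with finitely many ramified primes. We show that a subset of $L^s$ is Diophantine over the field $L$ if and only if it is listable and invariant under an open subgroup of the Galois group. In particular $\Z$, the ring of integers and the group of roots of unity are Diophantine over $\Q(\mu_{p^\infty})$. The same description holds for the cyclotomic $\Z_p$-extension of a totally real field, and for all its quadratic extensions, whenever the narrow class groups in the tower have bounded $2$-rank. The proof is conditional on two statements: the finiteness of the $2$-primary Shafarevich--Tate groups of elliptic curves, and a weak effective height inequality on one curve of genus two.
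\end{abstract}

\maketitle

\section{Introduction}

Hilbert's Tenth Problem asked for an algorithm deciding whether a polynomial equation has a solution in integers. Davis, Putnam, Robinson and Matiyasevich showed that there is none by proving much more: they determined all the sets that such equations can define.

\begin{definition}
Let $R$ be a ring. A subset of $R^s$ is \emph{Diophantine over $R$} if it is a projection of the set of solutions in $R$ of a finite system of polynomial equations with coefficients in $R$. If $R$ is computable, a subset of $R^s$ is \emph{listable} if an algorithm enumerates its elements.
\end{definition}

The DPRM theorem says that the two notions agree over $\Z$ (see \cite{Mat}). It now holds over the ring of integers of every number field, by \cite{KP} and \cite{ABHS}. In 2026 OpenAI showed that Hilbert's Tenth Problem over $\Q$ is undecidable \cite{OA1}. Bhargava and Burungale then gave Diophantine definitions of $\Z$ over $\Q$ \cite{BB1} and over number fields \cite{BB2}. We will use their result in the following form.

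\begin{theorem}[{\cite[Theorem B]{BB2}}]\label{thm:BB}
Let $K$ be a number field and let $\Theta\subset K$ be a finite set containing $0$. Let $S_0$ be a finite set of primes outside which the elements of $\Theta$ are integral and have distinct reductions. For $u\in K\setminus\Theta$, let $D(u)$ be the product of the norms of the primes $\pp\notin S_0$ at which some $u-\theta$, $\theta\in\Theta$, has positive odd order. If the logarithmic height satisfies $h(u)\le CD(u)^\kappa$ for some constants $C,\kappa$ and all $u$, then $\Z$ is Diophantine over $K$.
\end{theorem}

Less is known in infinite degree. Videla proved that cyclotomic towers have undecidable first-order theory \cite{Vi}; see also \cite{Sh3} and \cite{MRS2}. Existential results for rings of integers are in \cite{Sh2} and \cite{MRS1}. The starting point of this paper is the last theorem of Shlapentokh's paper \cite{Sh1}. Given an infinite extension over which an elliptic curve is finitely generated of rank one, that theorem constructs a class Diophantine model of $\Z$ over a subring in which a set of primes of density one is inverted.

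Here we invert all the primes, and we determine all the Diophantine sets. For a number field $k$, let $\rho(k)$ be the $2$-rank of its narrow class group. For an algebraic extension $M$ of $\Q$, let $\rho(M)\le\infty$ be the least $n$ such that $M$ is an increasing union of number fields $k$ with $\rho(k)\le n$.

\begin{definition}\label{def:adm}
Let $\Sigma$ be a finite non-empty set of primes, and let $B$ be the compositum of the cyclotomic $\Z_p$-extensions of $\Q$ for $p\in\Sigma$. Let $F$ be a totally real number field, and put $L_0=FB$. If $\rho(L_0)<\infty$, we call every extension $L$ of $L_0$ of degree at most two \emph{admissible}.
\end{definition}

Every infinite abelian extension of $\Q$ with finitely many ramified primes is admissible, and so are many non-abelian fields (Proposition \ref{prop:examples}). For $\Sigma=\{2\}$, the condition $\rho(L_0)<\infty$ is Iwasawa's conjecture $\mu=0$ for $F(\sqrt{-1})$.

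An admissible field has the form $L=K_1B$ with $K_1$ a number field, so it is computable and abelian over $K_1$. Call a subset of $L^s$ \emph{stable} if it is invariant under an open subgroup of $\Gal(L/K_1)$. A Diophantine set is listable. It is also stable, because its definition involves finitely many coefficients.

Our converse needs two hypotheses. Write $\exp_e$ for the $e$-fold iterate of the exponential function and $\Delta_k$ for the discriminant of $k$. Put
\[
g(X)=X(X-1)(X+31),\qquad f(X)=g(X)(X+1)(X+2)(X+3).
\]
\begin{itemize}
\item[(H1)] The Shafarevich--Tate group of every elliptic curve over a number field has finite $2$-primary part.
\item[(H2)] There are constants $c,e$ such that every algebraic point $P=(u,v)$ with $v^2=f(u)$ satisfies
\[
h(u)\le c\log|\Delta_{\Q(P)}|+\exp_e([\Q(P):\Q]).
\]
\end{itemize}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $L$ be admissible. A subset of $L^s$ is Diophantine over $L$ if and only if it is listable and stable.
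\end{theorem}

\begin{corollary}
Assume {\rm(H1)} and {\rm(H2)}, and let $L$ be admissible. Then $\Z$, the ring of integers $O_L$, the group of roots of unity of $L$, the field $L_0$, and the complements of these sets are Diophantine over $L$. Hilbert's Tenth Problem over $L$ is undecidable.
\end{corollary}

We do not prove (H1) or (H2). A proof of the finiteness of Shafarevich--Tate groups has been announced; see the bibliography of \cite{FH}. By the argument of Elkies \cite{El}, (H2) follows from the $abc$ inequality over number fields, provided that its constant grows no faster than a fixed tower of exponentials in the degree. The uniform $abc$ conjecture asks for much more, namely a constant independent of the degree. Effective forms of the $abc$ and Vojta inequalities in bounded degree were announced in December 2026 in \cite{AAC} and \cite{OA2}, and the constants quoted in \cite[\S3.1]{PN} are towers of fixed height. We have checked neither these proofs nor their dependence on the degree, so we keep both statements as hypotheses. The method does not reach $\Q^{\mathrm{ab}}$, or the cyclotomic tower of an arbitrary number field.

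Several ideas below come from earlier work. Testing the parity of poles, and bounding heights by primes of odd order, come from \cite{OA1} and \cite{BB1}. The surface in Proposition \ref{prop:parity} is a deformation of one used by Sun (see \cite[Theorem 3.6]{PN}). The approximation of squares by quotients of coordinates is Poonen's \cite{Po1}, in the form used in \cite{Sh1}. Lemma \ref{le:two} follows \cite{Po2} and \cite{Di}. The choice of elliptic curve follows Greenberg's criterion for the vanishing of the $2$-adic $\mu$-invariant \cite[\S5]{Gr}. The main additional steps are an unconditional bound for degrees (Theorem \ref{thm:degree}), a Diophantine relation of exponential growth that works in any rank (Proposition \ref{prop:growth}), and the identification of Galois orbits in Section \ref{sec:listable}.

\begin{notation}
The following notation is used throughout.
\begin{itemize}
\item The field $L$ is admissible, and $L_0,K_1,\Sigma$ are as above.
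\item The absolute logarithmic height is $h$.
\item Let $S$ be a finite set of rational primes containing $2,3,5,7,29,31$, the primes ramified in $L$, and the prime factors of the integers $d_0$ and $N$ chosen in Sections \ref{sec:curves} and \ref{sec:local}. These two integers do not depend on $S$.
\item A prime $\pp$ of $L$ is \emph{good} if it does not lie above $S$. At a good prime, $\ord_\pp$ takes values in $\Z$ on $L^*$, and the roots of $f$ have distinct reductions.
\item For a tuple $\ba$ of non-zero elements of $L$, let $\Odd(\ba)$ be the set of good primes at which some entry has positive odd order. Let $m(\ba)$ be the product of the distinct rational primes below $\Odd(\ba)$.
\item For a finite set $T$ of rational primes and an algebraic field $M$, let $\nu_T(M)$ be the number of primes of $M$ above $T$.
\item Put $u(x)=4+(48x)^2$ and $\Phi(x)=f(u(x))$.
\item ``Unramified'' refers to finite primes only. The letter $c$ denotes positive constants that depend only on the fixed data and may change from line to line.
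\end{itemize}
\end{notation}

\section{An Outline of the Proof}

Theorem \ref{thm:BB} cannot be applied directly, because its auxiliary variables would range over $L$. We must first confine variables to a number field.

Suppose that an elliptic curve $\calE$ has an infinite group $\calE(L)=\calE(K)$, where $K$ is a number field. The coordinates of its points form an infinite Diophantine subset of $K$. We can ask that an element $x\in L$ be congruent to a quotient of such coordinates, modulo a set of primes determined by other points of $\calE(L)$. This set of primes is invariant under $\Gal(L/K)$, so $x$ is then congruent to each of its conjugates. If the set is large compared with the height and the degree of $x$, the product formula forces $x\in K$.

The difficulty is to force the set to be large. Our Diophantine conditions detect a prime only when some element has odd order there, so we can measure $x$ only by $m(\Phi(x))$. In Section \ref{sec:curves} a descent bounds the degree of $x$ by a fixed tower of exponentials in this number, and (H2) then bounds the height in the same way.

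It remains to produce a tower of exponentials. Let $r$ be the rank of $\calE(L)$. We ask for $r+1$ points lying at strictly increasing depths in the formal group at each detected prime. These points satisfy a linear relation, and its first non-zero coefficient must be divisible by all the residue characteristics. Hence one of the points has very large height, and its coordinates supply an exponentially larger set of detected primes. A fixed number of repetitions suffices.

Once $\Z$ is Diophantine, an integer parameter confines any tuple to a computable finite set. One further condition on primes of odd order selects a Galois orbit in that set.

\section{Elliptic Curves}\label{sec:curves}

Let $E$ be the curve $Y^2=g(X)$. For $d\ne0$ consider its quadratic twist and the $2$-isogenous curve
\[
E_d\colon Y^2=X(X^2+30dX-31d^2),\qquad E'_d\colon Y^2=X(X^2-60dX+1024d^2).
\]
Their $j$-invariants have $2$-adic orders $-2$ and $-4$ respectively. In particular $E$ has no complex multiplication. Only finitely many torsion points of $E$ have degree at most two, so we can fix a positive integer $d_0=g(n)$, $n\in\Z$, for which $E_{d_0}(\Q)$ is infinite. Put $\calE=E_{d_0}$.

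In this section $T$ is a finite set of primes containing $S$. The facts that we need about $\rho$ and $\nu_T$ are in the Appendix.

\begin{lemma}\label{le:real}
Let $M$ be a totally real algebraic field unramified outside $T$, and let $d\in M^*$ have even order at all primes outside $T$. Then $\rank E_d(M)\le2(\rho(M)+\nu_T(M))$.
\end{lemma}

\begin{proof}
We may assume that $M$ is a number field. Let $\phi\colon E_d\to E'_d$ be the isogeny with kernel generated by $(0,0)$. The $X$-coordinates induce injections
\[
\alpha\colon E_d(M)/\hat\phi E'_d(M)\to M^*/M^{*2},\qquad
\alpha'\colon E'_d(M)/\phi E_d(M)\to M^*/M^{*2}.
\]
Their images consist of classes of even order outside $T$, and the rank is at most the sum of their dimensions \cite[X.4]{Sil}. We bound each dimension by $\rho(M)+\nu_T(M)$.

The polynomial $X^2-60dX+1024d^2$ is positive at every real place. Thus the image of $\alpha'$ is totally positive, and Lemma \ref{le:classes}(2) applies.

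Let $v$ lie above $2$. Over an extension $M'$ of $M_v$ of degree at most two, $E_d$ is a Tate curve with some parameter $q$. The orders of the $j$-invariants show that $E'_d$ has parameter $q^2$. Up to sign, $\hat\phi$ is therefore the natural map $M'^*/q^{2\Z}\to M'^*/q^{\Z}$, which is surjective. So the values of $\alpha$ become squares in $M'$, and they occupy at most two classes in $M_v^*/M_v^{*2}$. Hence a subspace of codimension at most $\nu_T(M)$ in the image of $\alpha$ consists of classes that are squares above $2$ and have even order everywhere. These classes define unramified extensions, so this subspace has dimension at most $\rho(M)$.
\end{proof}

Call an element of $L$ totally positive if it is positive under every real embedding. If there is no real embedding, this is no condition.

\begin{lemma}\label{le:twist}
If $d\in L^*$ is totally positive and has even order outside $T$, then $\rank E_d(L)\le c\,\nu_T(L)$, with $c$ independent of $d$ and $T$.
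\end{lemma}

\begin{proof}
By Lemma \ref{le:real} we may assume that $L=L_0(\sqrt\delta)\neq L_0$. Let $\bar d$ be the conjugate of $d$ over $L_0$. Then $d\bar d$ is totally positive, so $M=L_0(\sqrt{d\bar d})$ is totally real. Since $(\sqrt d\pm\sqrt{\bar d})^2\in M$, the field
\[
H=L\bigl(\sqrt d,\sqrt{\bar d}\bigr)=M\bigl(\sqrt\delta,\ \sqrt d+\sqrt{\bar d},\ \sqrt d-\sqrt{\bar d}\bigr)
\]
is multiquadratic over $M$, of degree at most $8$. It is unramified outside $T$. Therefore $\rank E(H)$ is the sum of the ranks over $M$ of at most $8$ twists to which Lemma \ref{le:real} applies. We have $\nu_T(M)\le2\nu_T(L)$, and $\rho(M)\le2(\rho(L_0)+\nu_T(L))$ by Lemma \ref{le:up}. Finally, $E_d(L)$ embeds in $E(H)$.
\end{proof}

\begin{lemma}\label{le:galois}
Let $H/K_1$ be a Galois extension with metabelian group, and suppose that $\rank E(H)\le R<\infty$. Then $E(H)$ is finitely generated. Its points have degree at most $c\,3^{R^2}$ over $\Q$, with $c$ independent of $H$.
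\end{lemma}

\begin{proof}
By Serre's open image theorem \cite{Se1}, the Galois image on the torsion of $E$ over $K_1$ contains a subgroup of finite index in $\mathrm{SL}_2(\Z)$. The second derived group of this subgroup is not solvable, so it contains a matrix that does not have $1$ as an eigenvalue. Hence the torsion points of $E$ over the maximal metabelian extension of $K_1$ form a finite group $\calT$.

The group $\Gal(H/K_1)$ acts on $E(H)\otimes\Q$ through a finite quotient, which has order at most $3^{R^2}$ by Minkowski's bound. If $\sigma$ lies in the kernel of this action and $P\in E(H)$, then $\sigma P-P\in\calT$. So $P$ has at most $\#\calT\cdot3^{R^2}$ conjugates over $K_1$. Further, $\#\calT\cdot E(H)$ is defined over a number field, and the Mordell--Weil theorem gives finite generation.
\end{proof}

\begin{corollary}\label{cor:fg}
There is a number field $K$ with $K_1\subset K\subset L$ and $\calE(L)=\calE(K)$.
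\end{corollary}

\begin{proof}
The rank of $E$ over $L(\sqrt{d_0})$ is finite by Lemmas \ref{le:twist} and \ref{le:count}. Apply Lemma \ref{le:galois} to this field.
\end{proof}

\begin{theorem}\label{thm:degree}
There is an integer $e$ with the following property. Let $x\in L$, and suppose that $6x$ is integral at all primes above $2$. Then $\Phi(x)\ne0$ and
\[
[\Q(x):\Q]\le\exp_e\bigl(m(\Phi(x))\bigr).
\]
\end{theorem}

\begin{proof}
Put $u=u(x)$. Above $2$ we have $u\equiv4\pmod{64}$. Hence $f(u)\ne0$, and $g(u)$ is a local square, because $g(4)=4\cdot105$ is a square in $\Q_2$. Also $g(u)$ is totally positive.

Let $m=m(\Phi(x))$, and let $T$ consist of $S$ and the prime factors of $m$. At good primes the poles of $u$ have even order, and at most one factor of $f(u)$ has a zero. So $g(u)$ has even order outside $T$.

For a number field $k$ with $K_1\subset k\subset L$, let $U(k)\subset k^*/k^{*2}$ be the group of classes that are totally positive, are squares above $2$, and have even order outside $T$. Let $U\subset L^*/L^{*2}$ be the union of the images of these groups. It contains the class of $g(u)$ and is invariant under $\Gal(L/K_1)$. By Lemma \ref{le:classes}(1) its dimension is at most $\rho(L)+\nu_T(L)$, and $\rho(L)$ is finite by Lemma \ref{le:up}.

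The field $H=L(\sqrt U)$ is thus Galois and metabelian over $K_1$. By Lemma \ref{le:twist},
\[
\rank E(H)=\sum_{d\in U}\rank E_d(L)\le c\,\nu_T(L)\,2^{\nu_T(L)},
\]
and $\nu_T(L)\le c\,m^c$ by Lemma \ref{le:count}. Since $(u,\sqrt{g(u)})\in E(H)$, Lemma \ref{le:galois} bounds the degree of $u$, and hence that of $x$. The constants are absorbed by increasing $e$.
\end{proof}

\begin{corollary}\label{cor:height}
Assume {\rm(H2)}.
\begin{enumerate}
\item After increasing $e$, every $x$ as in Theorem \ref{thm:degree} also satisfies $h(x)\le\exp_e(m(\Phi(x)))$.
\item If $x\in K$ and $\Phi(x)\ne0$, then $h(x)\le c\log(2m(\Phi(x)))$.
\item $\Z$ is Diophantine over $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
A number field $k$ of degree $n$ that is unramified outside $T$ satisfies
\begin{equation}\label{eq:disc}
\log|\Delta_k|\le n\sum_{q\in T}\log q+n\,\#T\log n
\end{equation}
(see \cite[\S1.3]{Se2}). For (1), apply this to $\Q(x,\sqrt{\Phi(x)})$, with $T$ as in the preceding proof, and use Theorem \ref{thm:degree} and (H2).

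Now let $u\in K$ with $f(u)\ne0$. As $f$ has even degree, $K(\sqrt{f(u)})$ is ramified only above $S$ and the prime factors of $m(f(u))$. Its degree is bounded, so \eqref{eq:disc} and (H2) give $h(u)\le c\log(2m(f(u)))$. Taking $u=u(x)$ proves (2). The same inequality verifies the hypothesis of Theorem \ref{thm:BB}, with $\Theta$ the set of roots of $f$.
\end{proof}

\section{Diophantine Conditions at Primes}\label{sec:local}

\begin{lemma}\label{le:two}
There is a Diophantine set $\calJ$ with $O_L\subset\calJ\subset L$ such that $6x$ is integral above $2$ for every $x\in\calJ$.
\end{lemma}

\begin{proof}
Choose an odd prime $\ell>[K_1:\Q]$ outside $\Sigma$. All local degrees of number fields contained in $L$ are prime to $\ell$. Let $A$ be a central division algebra of degree $\ell$ over $\Q$ ramified exactly at $2$ and $3$. Choose a monic $\varphi\in\Z[X]$ of degree $\ell$, with constant term $-1$, that is irreducible modulo $2$ and modulo $3$. Let $t_0$ be the sum of its roots. Define $\calJ$ as the set of $x$ for which $t_0+6x$ is the reduced trace of an element of $A\otimes L$ of reduced norm $1$.

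Over each number field in $L$, the algebra remains a division algebra at the primes above $2$. An element of norm $1$ is integral there, and so is its trace.

Conversely, let $x\in O_L$ and $k=\Q(x)$. The polynomial $\varphi-6xX^{\ell-1}$ is irreducible modulo every prime of $k$ above $2$ or $3$. The field that it defines therefore splits $A\otimes k$ and embeds in it. A root has reduced norm $1$ and reduced trace $t_0+6x$.
\end{proof}

We need the following theorem of Harpaz and Skorobogatov. It is our only use of (H1).

\begin{theorem}[{\cite[Theorem A]{HS}}]\label{thm:HS}
Assume {\rm(H1)}. Let $g_1,g_2$ be irreducible quartic polynomials over a number field $k$, each with Galois group $S_4$. Let $w_1,w_2$ be distinct primes of $k$, not dividing $6$, at which all the coefficients are integral and $\ord_{w_j}\operatorname{disc}(g_i)=\delta_{ij}$. If the Kummer surface $z^2=g_1(s)g_2(t)$ is everywhere locally soluble, then its $k$-points are Zariski dense.
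\end{theorem}

Choose six distinct primes $w_i,w'_i,w''_i>7$ ($i=1,2$) unramified in $L$. By the Chinese Remainder Theorem there are monic quartics $G_1,G_2\in\Z[X]$ with constant term $1$ such that
\begin{align*}
G_i&\equiv((X+1)^2+w_iX)(X^2+1)\pmod{w_i^2},& G_i&\equiv X^4+1\pmod{w_{3-i}},\\
G_i&\equiv(X+2)^3(X+8^{-1})+w'_iX\pmod{w_i'^2},& G_i&\equiv(X+1)^4+w''_iX\pmod{w_i''^2}.
\end{align*}
Write $G_1=X^4+a_3X^3+a_2X^2+a_1X+1$. Changing $a_1$ within its residue class, we may assume that $a_1$ and $\eta=8a_1-4a_2a_3+a_3^3$ are non-zero. Let $N$ be the product of $13!$, $a_1$, $\eta$ and the six primes. Let $\calD$ be the Diophantine set of those $b\in L$ for which
\begin{equation}\label{eq:kummer}
z^2=(1+Nb)\bigl(G_1(s)-N^2b^2\bigr)\bigl(G_2(t)-N^2b^2\bigr)
\end{equation}
has a solution in $L$ with $z\ne0$.

\begin{proposition}\label{prop:parity}
No element of $\calD$ has a pole of odd order at a good prime. If {\rm(H1)} holds, then $O_L\subset\calD$.
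\end{proposition}

\begin{proof}
Put $y=Nb$. Suppose that $\ord_\pp y$ is negative and odd at a good prime. The order of a value of $G_i$ is either non-negative or divisible by $4$, whereas $\ord_\pp y^2\equiv2\pmod4$. So the last two factors in \eqref{eq:kummer} have even order and the first has odd order. This is impossible.

Now let $b\in O_L$ and $k=\Q(b)$. We apply Theorem \ref{thm:HS} to $g_1=(1+y)(G_1-y^2)$ and $g_2=G_2-y^2$. The polynomials $G_i-y^2$ satisfy the congruences imposed on $G_i$. The six primes are unramified in $k$, and $1+y$ is a unit above them. The first two congruences give the conditions on the discriminants, which in particular are not squares. By the fourth, $g_i(X-1)$ is Eisenstein above $w''_i$, so $g_i$ is irreducible. By the third, $g_i(X-2)$ has a root of order $1/3$ above $w'_i$. The Galois group is thus transitive, has order divisible by $3$, and is not contained in $A_4$. Hence it is $S_4$.

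It remains to find a smooth point over each completion.
\begin{itemize}
\item At a real place take $t$ large. If $1+y>0$, take $s$ large too. If $1+y<0$, then $y^2>1$, and we take $s=0$.
\item If $\pp\mid N$, then $1+y$ is a local square. So are the other two factors when $s$ and $t$ have poles of high order.
\item If $\pp\mid1+y$, then $0$ is a simple root of $G_1-y^2$ modulo $\pp$. By Hensel's lemma $g_1$ has a simple local root, which gives a smooth point with $z=0$.
\item If $\pp\nmid N(1+y)$, the residue field has $q\ge17$ elements. The expression $\eta$ vanishes for the square of a monic quadratic, so $G_1-y^2$ is not a square modulo $\pp$. By Weil's bound, it takes a value in each non-zero square class at least $(q-4-3\sqrt q)/2>0$ times. Choose $t$ with $g_2(t)$ a unit, and then choose $s$ so that the right side of \eqref{eq:kummer} is a square unit.\qedhere
\end{itemize}
\end{proof}

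\begin{definition}
For $a,b\in L$, write $a\preceq b$ if $a\ne0$ and there is $v\in L$ with
\[
av^2\in\calD\qquad\text{and}\qquad(1+av)^2b^2/a\in\calD.
\]
For a tuple $\ba$, write $\ba\preceq b$ if this holds for every entry. These relations are Diophantine.
\end{definition}

\begin{lemma}\label{le:prec}
Let $a\in L^*$ and $b\in L$.
\begin{enumerate}
\item If $a\preceq b$, then $\ord_\pp b>0$ for all $\pp\in\Odd(a)$.
\item Assume {\rm(H1)}. If $\ord_\pp b\ge\ord_\pp a$ at every prime of $\Q(a,b)$ with $\ord_\pp a>0$, then $a\preceq b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\pp\in\Odd(a)$. Each of the two elements of $\calD$ in the definition is zero or has odd order at $\pp$, so both are integral at $\pp$. The first gives $\ord_\pp(av)\ge\frac12\ord_\pp a>0$, so that $1+av$ is a unit. The second then gives $2\ord_\pp b\ge\ord_\pp a$.

(2) The numerator ideal of $a$ is coprime to the denominator ideal of $b^2/a$. Choose $y$ in the former with $1+y$ in the latter, and put $v=y/a$. Then $v$, $av^2=yv$ and $(1+y)^2b^2/a$ are algebraic integers.
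\end{proof}

\section{A Diophantine Definition of $\Z$}

From now on we assume (H1) and (H2). Let $K$ be as in Corollary \ref{cor:fg}, and let $r\ge1$ be the rank of $\calE(L)$. Points are understood to be affine, with non-zero first coordinate $X(P)$.

\begin{definition}
For tuples $\ba,\ba'$ of non-zero elements of $L$, write $\ba\rightsquigarrow\ba'$ if there are $P_0,\dots,P_r\in\calE(L)$ with
\[
\ba\preceq\frac1{X(P_0)},\qquad \ba\preceq\frac{X(P_{i-1})}{X(P_i)}\quad(1\le i\le r),\qquad
\ba'=\bigl(\Phi(X(P_i))\bigr)_{0\le i\le r}.
\]
For tuples $\ba$ of a given length this relation is Diophantine. The entries of $\ba'$ lie in $K$.
\end{definition}

\begin{proposition}\label{prop:growth}
For every $\ba$ there is $\ba'$ with $\ba\rightsquigarrow\ba'$. Whenever $\ba\rightsquigarrow\ba'$, we have
\[
m(\ba')\ge\tfrac12\exp\bigl(c\,m(\ba)^{2/r}\bigr).
\]
\end{proposition}

\begin{proof}
Let $Q\in\calE(\Q)$ have infinite order. As $j\to\infty$, the points $[j!]Q$ tend to the origin at every prime. Take the $P_i$ from this sequence, each sufficiently far beyond the previous one, and with $\Phi(X(P_i))\ne0$. Lemma \ref{le:prec}(2) then gives the first assertion.

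For the second, let $H=\max_ih(X(P_i))$. By the theory of the canonical height, the coordinates of the $P_i$ in a basis of $\calE(K)$ modulo torsion are at most $c(1+H)^{1/2}$ in absolute value. Cramer's rule, followed by multiplication by the order of the torsion group, gives a non-trivial relation
\[
n_0P_0+\dots+n_rP_r=O,\qquad |n_i|\le c(1+H)^{r/2}.
\]
Let $i$ be the least index with $n_i\ne0$.

Let $\pp\in\Odd(\ba)$ have residue characteristic $q$. The model of $\calE$ has good reduction at $\pp$. For $j\ge1$, the origin and the points with $\ord_\pp X\le-2j$ form a subgroup $\calE_j$, and $\calE_j/\calE_{j+1}$ is killed by $q$ \cite[IV.3, VII.2]{Sil}. By Lemma \ref{le:prec}(1),
\[
0>\ord_\pp X(P_0)>\dots>\ord_\pp X(P_r).
\]
So for some $j\ge1$ we have $P_i\in\calE_j\setminus\calE_{j+1}$, while the later points lie in $\calE_{j+1}$. The relation shows that $n_iP_i\in\calE_{j+1}$, and hence $q\mid n_i$.

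Since $i$ does not depend on $\pp$, it follows that $m(\ba)\le|n_i|\le c(1+H)^{r/2}$. By Corollary \ref{cor:height}(2) we have $1+H\le c\log(2m(\ba'))$. The two inequalities give the assertion.
\end{proof}

\begin{proposition}\label{prop:Z}
Both $K$ and $\Z$ are Diophantine over $L$.
\end{proposition}

\begin{proof}
Let $\psi(m)=\frac12\exp(cm^{2/r})$ be the function in Proposition \ref{prop:growth}. Fix a prime $q_*\notin S$ so large that $\psi(\psi(m))\ge\exp(m)$ for all $m\ge q_*$. Let $e$ be as in Corollary \ref{cor:height}(1), and put $J=2(e+3)$. Let $D$ be the set of $x\in\calJ$ for which there are tuples $\ba_1,\dots,\ba_J$ and points $P,P'\in\calE(L)$ with
\[
\ba_0:=(\Phi(x),q_*)\rightsquigarrow\ba_1\rightsquigarrow\dots\rightsquigarrow\ba_J,
\qquad \ba_J\preceq x-\frac{X(P)}{X(P')}.
\]
This set is Diophantine.

First let $x=n^2$, with $n$ a non-zero integer. The tuples exist by Proposition \ref{prop:growth}. Take $P=[j!]Q$ and $P'=[n]P$. The expansion of $[n]$ in the formal group shows that $X(P)/X(P')\to n^2$ at every prime as $j\to\infty$. So $n^2\in D$ by Lemma \ref{le:prec}(2).

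Next let $x\in D$, and suppose that $\sigma x\ne x$ for some $\sigma\in\Gal(L/K)$. The set $\Odd(\ba_J)$ and the quotient $X(P)/X(P')$ are invariant under $\sigma$. By Lemma \ref{le:prec}(1), both $x$ and $\sigma x$ are congruent to this quotient at every prime of $\Odd(\ba_J)$. Therefore $m(\ba_J)$ divides the norm of the numerator ideal of $x-\sigma x$ in $\Q(x,\sigma x)$. Put $Z=\exp_e(m(\ba_0))$. This number bounds both the degree and the height of $x$, so
\[
\log m(\ba_J)\le[\Q(x,\sigma x):\Q]\,h(x-\sigma x)\le Z^2(2Z+\log2)\le3Z^3.
\]
On the other hand $m(\ba_J)\ge\exp_{e+3}(m(\ba_0))$, so that $\log m(\ba_J)\ge\exp_2(Z)>3Z^3$. This contradiction shows that $D\subset K$.

Every rational number is a quotient of two differences of elements of $D\cup\{0\}$. Hence $K$ is the set of linear combinations of a fixed $\Q$-basis of $K$ with such quotients as coefficients. So $K$ is Diophantine over $L$, and by Corollary \ref{cor:height}(3) so is $\Z$.
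\end{proof}

\section{Listable Sets}\label{sec:listable}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\calX\subset L^s$ be listable and invariant under $\Gal(L/K')$, where $K'$ is a number field with $K_1\subset K'\subset L$. The set
\[
\{(j,j\mathbf x): j\in\Z_{>0},\ \mathbf x\in\calX,\ j\mathbf x\in O_L^s\}
\]
has the same two properties, and $\calX$ is Diophantine if this set is. So we may assume that $\calX\subset O_L^s$.

By Theorem \ref{thm:degree}, Corollary \ref{cor:height}(1) and Lemma \ref{le:prec}(1), there is a computable function $\beta$ with the following property. If $m\in\Z_{>0}$, $x\in\calJ$ and $\Phi(x)\preceq m$, then $\beta(m)$ bounds the degree and the coefficients of the minimal polynomial of $x$ over $\Z$. Let $\calY_m$ be the set of tuples in $L^s$ whose entries all satisfy this bound. It is finite and invariant under $\Gal(L/K')$. It can be computed from $m$, because it lies in the fixed field of the $\beta(m)!$-th powers in $\Gal(L/K_1)$.

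For $\lambda\in\Z$ put $\ell_\lambda(\mathbf y)=\sum_i\lambda^{i-1}y_i$. Let $\calR$ be the set of $(m,\lambda,a,b)\in\Z_{>0}\times\Z^2\times K'$ such that each $\mathbf y\in\calY_m$ either lies in $\calX$ or admits a good prime $\pp$ with
\begin{equation}\label{eq:exclude}
\ord_\pp(\ell_\lambda(\mathbf y)-a)=1,\qquad\ord_\pp b=0.
\end{equation}
Each of these finitely many conditions can be confirmed by a search, so $\calR$ is listable. Write $b$ in a $\Q$-basis of $K'$ with a common denominator. Then the DPRM theorem and Proposition \ref{prop:Z} show that $\calR$ is Diophantine over $L$. We claim that $\mathbf x\in\calX$ if and only if there is $(m,\lambda,a,b)\in\calR$ with
\begin{equation}\label{eq:final}
x_i\in\calJ\ \text{ and }\ \Phi(x_i)\preceq m\quad(1\le i\le s),\qquad \ell_\lambda(\mathbf x)-a\preceq b.
\end{equation}

If \eqref{eq:final} holds, then $\mathbf x\in\calY_m$. By Lemma \ref{le:prec}(1), condition \eqref{eq:exclude} is impossible for $\mathbf y=\mathbf x$. Hence $\mathbf x\in\calX$.

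Conversely, let $\mathbf x\in\calX$. Its entries lie in $O_L\subset\calJ$. Choose a positive integer $m$ divisible by all the non-zero algebraic integers $\Phi(x_i)$. Then $\Phi(x_i)\preceq m$, and so $\mathbf x\in\calY_m$. Choose $\lambda$ so that $\ell_\lambda$ is injective on $\calY_m$. Put $\xi=\ell_\lambda(\mathbf x)$, and let $\gamma\in O_{K'}[X]$ be its minimal polynomial over $K'$.

Every root of $\gamma$ has the form $\ell_\lambda(\sigma\mathbf x)$, with $\sigma\mathbf x\in\calX\cap\calY_m$. Therefore $\gamma(\ell_\lambda(\mathbf y))\ne0$ for all $\mathbf y\in\calY_m\setminus\calX$. Let $k$ be the number field generated over $K'$ by the entries of the tuples in $\calY_m$. For each $\mathbf y\in\calY_m\setminus\calX$, choose a prime $\qq_{\mathbf y}$ of $k$ at which $\ell_\lambda(\mathbf y)$ is integral and $\gamma(\ell_\lambda(\mathbf y))$ is a unit. We take these primes above distinct rational primes $q_{\mathbf y}\notin S$ that split completely in $k$.

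Since $O_k/\qq_{\mathbf y}^2=\Z/q_{\mathbf y}^2\Z$, there is an integer $a\ne\xi$ such that $\ell_\lambda(\mathbf y)-a$ has order $1$ at $\qq_{\mathbf y}$ for every such $\mathbf y$. Put $b=\gamma(a)$. Then $b\equiv\gamma(\ell_\lambda(\mathbf y))\not\equiv0$ modulo $\qq_{\mathbf y}$, so $(m,\lambda,a,b)\in\calR$. Finally, $\xi-a$ divides $b$ in $O_L$, so $\xi-a\preceq b$ by Lemma \ref{le:prec}(2). This proves the claim, and \eqref{eq:final} is a Diophantine definition of $\calX$.
\end{proof}

\section{Appendix}

We collect the standard facts about primes and class groups that were used above.

\begin{lemma}\label{le:count}
For every finite set $T$ of primes, $\nu_T(L)\le c\prod_{q\in T}q^c$.
\end{lemma}

\begin{proof}
The $\Z_p$-extension of $\Q$ has one prime above $p$. The number of its primes above $q\ne p$ divides $q^{2(p-1)}-1$. A decomposition group in $\Gal(B/\Q)=\prod_{p\in\Sigma}\Z_p$ is the product of its projections. So $L$ has at most $[K_1:\Q]\prod_{p\in\Sigma}q^{2p}$ primes above $q$.
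\end{proof}

\begin{lemma}\label{le:classes}
Let $k$ be a number field, and let $T$ be a finite set of primes containing $2$. Among the classes in $k^*/k^{*2}$ of even order outside $T$, each of the following subspaces has dimension at most $\rho(k)+\nu_T(k)$:
\begin{enumerate}
\item the classes that are squares at all primes above $2$;
\item the totally positive classes, if $k$ is totally real.
\end{enumerate}
\end{lemma}

\begin{proof}
Requiring even order above $T$ as well imposes at most $\nu_T(k)$ linear conditions. In case (1) the remaining classes define unramified extensions.

In case (2), let $V$ be the group of all classes of even order everywhere. Its dimension is $n+\rho_0$, where $n=[k:\Q]$ and $\rho_0$ is the $2$-rank of $\Cl(k)$. The sequence
\[
V\longrightarrow\{\pm1\}^n\longrightarrow\Cl^+(k)/2\longrightarrow\Cl(k)/2\longrightarrow0
\]
is exact. So the image of $V$ has dimension $n-\rho(k)+\rho_0$, and the totally positive part of $V$ has dimension $\rho(k)$.
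\end{proof}

\begin{lemma}\label{le:up}
If $M'/M$ is a quadratic extension of algebraic fields, both unramified over $\Q$ outside $T$, then $\rho(M')\le2(\rho(M)+\nu_T(M))$.
\end{lemma}

\begin{proof}
We may assume that these are number fields. Let $A=\Cl^+(M')/2$ and $G=\Gal(M'/M)$. Then $\dim A\le2\dim A_G$. The unramified extension $H/M'$ with group $A_G$ is abelian over $M$. In $\Gal(H/M)$ the inertia groups have order at most $2$, and they are trivial outside $T$. The quotient by all of them is a quotient of $\Cl^+(M)$. So $\Gal(H/M)$ is generated by $\rho(M)+\nu_T(M)$ elements, and the same is true of its subgroup $A_G$.
\end{proof}

\begin{proposition}\label{prop:examples}
In Definition \ref{def:adm}, the condition $\rho(FB)<\infty$ holds in each of the following cases:
\begin{enumerate}
\item $F$ is obtained from a real abelian number field by finitely many successive quadratic extensions, and $\Sigma$ is arbitrary;
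\item $\Sigma=\{2\}$, and $F$ has odd narrow class number and only one prime above $2$.
\end{enumerate}
Every infinite abelian extension of $\Q$ with finitely many ramified primes is admissible.
\end{proposition}

\begin{proof}
(1) By Lemmas \ref{le:up} and \ref{le:count} we may assume that $F$ is abelian. For a layer $k$ we have $\rho(k)\le\rho(k(\sqrt{-1}))+1$, so it suffices to treat the tower over $F(\sqrt{-1})$. By the theorems of Washington \cite{Wa} and Friedman \cite{Fr}, the $2$-part of the class number of a sufficiently large layer does not depend on its levels at the odd primes of $\Sigma$. Since $2$-class groups inject in extensions of odd degree, neither does the $2$-class group itself. If $2\in\Sigma$, its rank is bounded in the remaining direction by the Ferrero--Washington theorem \cite{FW}.

(2) Let $H$ be the maximal unramified abelian $2$-extension of a layer. Then $\Gal(H/F)$ is a $2$-group, and only one prime of $F$ ramifies in $H$. Since $F$ has no unramified quadratic extension, an inertia group at this prime maps onto the Frattini quotient. So it is the whole group, and $H$ equals the layer.

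For the last assertion, the Kronecker--Weber theorem shows that the Galois group is a quotient of the product of a finite group and finitely many groups $\Z_p$. The field is therefore finite over the compositum $B$ of the $\Z_p$-extensions that it contains. Apply (1) to its maximal real subfield.
\end{proof}

\end{document}
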